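\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{remar}[prop]{Remark}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\Fp}{\mathbf F_p}
\newcommand{\Qp}{\mathbf Q_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\XX}{\mathfrak X}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\GG}{\mathcal G}
\newcommand{\mon}[1]{\langle #1\rangle}
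\title{Supersingular representations of $\GL_n(F)$ with simple pro-$p$ Iwahori invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Qp$ with residue field $\Fq$, let $I_1$ be the pro-$p$ Iwahori subgroup of $\GL_2(F)$ and let $\HH$ be its Hecke algebra over $\overline{\mathbf F}_p$. For $F=\Qp$, the work of Breuil \cite{Br} and Vign\'eras \cite{V1} shows that $\pi\mapsto\pi^{I_1}$ matches the irreducible admissible representations with the simple $\HH$-modules. Guided by the expectation that this holds for every $F$, Pa\v sk\=unas \cite{P} attached to each simple supersingular module $M$ an irreducible admissible representation $\pi$ with $M\subseteq\pi^{I_1}$. He pointed out that it was usually not known whether any $\pi$ satisfies $\pi^{I_1}\cong M$.

We answer this question for all $M$ if $q=p$, and for generic $M$ if $q\ne p$. The answer depends only on the residue field (Theorem \ref{summary}).
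\begin{itemize}
\item[(A)] \emph{If $q=p$, then every simple supersingular module is isomorphic to $\pi^{I_1}$ for an irreducible admissible representation $\pi$ of $\GL_2(F)$.}
\item[(B)] \emph{If $q\neq p$, then no generic simple supersingular module is isomorphic to $\pi^{I_1}$ for any smooth representation $\pi$.}
\end{itemize}
Genericity is the usual condition on $p$-adic digits, see Definition \ref{generic}. For fixed $[F:\Qp]$ the proportion of generic modules tends to $1$ as $p$ grows.

Both statements come from theorems about $\GL_n(F)$. If $F\neq\Qp$ is totally ramified and $p$ is odd, we write down explicit irreducible admissible supersingular representations of $\GL_n(F)$, for every $n\ge2$, whose invariants form a simple module of dimension $n$ (Theorem \ref{existence}). For $p\geq5$ infinitely many of them have the same module. If $q\neq p$, we show that a representation of $\GL_n(F)$ whose invariants contain a generic simple supersingular module always has further invariants, in a different block of $\HH$ (Theorem \ref{obstruction}). Consequently an irreducible admissible representation with simple generic invariants is then a principal series (Corollary \ref{principal}).

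Let us recall the earlier work. Breuil and Pa\v sk\=unas \cite{BP} showed that for unramified $F\neq\Qp$ there are far more supersingular representations than simple modules; see Schein \cite{Sc} and Sheth \cite{Sh} for other fields. Ollivier \cite{O} showed that the functor of invariants is in general not an equivalence. Kozio\l{} \cite{K} has recently extended this to split groups, using non-admissible irreducible representations such as those of \cite{LS,Hua}. These results do not decide which modules occur as $\pi^{I_1}$, since the method of diagrams prescribes only a subspace of the invariants. The invariants have been computed for the universal supersingular modules \cite{He}, and for representations in the cohomology of Shimura curves when $F$ is unramified \cite{HW,LMS}. For $F\neq \Qp$ they are not simple in these cases. As far as we know, the only earlier examples with simple supersingular invariants and $F\ne\Qp$ are those of \cite{P} with $q=p$ and $\chi=\chi^s$.

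We now describe the proofs. Section \ref{hecke} fixes our conventions on $\HH$. In Section \ref{LT} we let $\GL_n(F)$ act on the perfection of the $n$-th power of a Lubin--Tate formal group in characteristic $p$. This action is familiar from Weinstein's description of the Lubin--Tate tower \cite{We}. We take the top local cohomology $S$, which has a basis of monomials, and determine $S^{I_1}$ by an elementary argument. The centre acts freely on $S$ through Frobenius. Using the field of norms we show that taking invariants commutes with almost every specialisation of Frobenius.

Section \ref{KM} contains the obstruction. Suppose that all invariants lie in one generic block. We show that the lower unipotent subgroups of the minimal parahorics then act on a supersingular vector, through a certain number of steps, like the lowering operators of $\widehat{\mathfrak{sl}}_n$. Since $\SL_2(W(\Fq))\rightarrow\SL_2(\Fq)$ does not split, the root vector corresponding to $p$ kills the vectors obtained in this way. The bracket of $\widehat{\mathfrak{sl}}_n$ shows that it does not. For $n=2$ and $F$ unramified only one step is needed, and the argument is close to computations in \cite{BP} and \cite{Hu}. The graded Iwasawa algebra of $I_1$ was brought into the subject in \cite{BHHMS}. The lowering operators are what allows us to treat arbitrary ramification and rank.

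We do not treat non-generic modules when $q\neq p$, generic modules when $q=p$ and $n\geq3$, or fields of characteristic $p$.

\subsection{Notation}
Let $\oo$ be the ring of integers of $F$, $\varpi$ a uniformiser, $e$ the ramification index, and $q=p^f$. We put $k=\overline{\mathbf F}_p$, fix $\Fq\subset k$ and write $[a]$ for the Teichm\"uller lift of $a\in\Fq$. Representations are smooth and over $k$. Results of \cite{P} are quoted with the numbering of the arXiv version.

Let $n\ge2$, $G=\GL_n(F)$ and $K=\GL_n(\oo)$. Let $I$ be the group of matrices in $K$ which are upper triangular modulo $\varpi$, and $I_1$ its pro-$p$ radical. Let $H$ be the group of diagonal matrices with Teichm\"uller entries, and $\varepsilon_l:H\rightarrow k^\times$ the $l$-th entry, for $l\in\ZZ/n$. Two characters of $H$ are \emph{conjugate} if they differ by a permutation of the entries.

Let $\Pi\in G$ send the basis vector $\mathbf e_1$ to $\varpi\mathbf e_n$, and $\mathbf e_{l+1}$ to $\mathbf e_l$ for $l<n$. It normalises $I_1$, and $\Pi^n=\varpi$. Let $\iota_1:\GL_2(F)\rightarrow G$ be the upper left block, and define $\iota_i$ for $i\in\ZZ/n$ by $\iota_{i+1}=\Pi^{-1}\iota_i\Pi$. In $\GL_2(F)$ we put
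$$u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad u^-(b)=\begin{pmatrix}1&0\\b&1\end{pmatrix},\quad s=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad n_s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$

\section{Hecke algebra}\label{hecke}

The algebra $\HH=\mathrm{End}_G(\text{c-Ind}_{I_1}^Gk)$ acts on $\pi^{I_1}$ on the right. Its action is generated by those of $H$, of $\Pi^{\pm1}$, and of the operators
$$vT_i=\sum_{a\in\Fq}\iota_i\bigl(u([a])n_s^{-1}\bigr)v,\qquad i\in\ZZ/n.$$
Let $\HH_{\rm aff}$ be the subalgebra generated by $H$ and the $T_i$. The operator $T_i$ maps the $\chi$-eigenspace of $H$ to the $\chi^{s_i}$-eigenspace, where $s_i=\iota_i(s)$, and $\Pi$ also conjugates the characters. So every module is the direct sum of its components indexed by conjugacy classes of characters of $H$. We call these components blocks.

We use the following facts.
\begin{itemize}
\item[-] A character of $\HH_{\rm aff}$ is supersingular unless $H$ acts through the determinant and all the $T_i$ act by the same scalar. A finite dimensional simple $\HH$-module is supersingular if and only if it contains a supersingular character of $\HH_{\rm aff}$ \cite[\S6]{V2}.
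\item[-] An irreducible admissible $\pi$ is supersingular if and only if $\pi^{I_1}$ contains a simple supersingular module \cite[Theorem 5.3]{OV}.
\item[-] A non-zero $\pi$ has $\pi^{I_1}\neq0$, and $\pi$ is admissible if $\pi^{I_1}$ is finite dimensional \cite[Lemmas 2.1, 6.18]{P}.
\end{itemize}

\begin{defi}\label{generic}
Put $N=ne+4$. A character $\chi=\prod_l\varepsilon_l^{a_l}$ is generic if for all $l\neq l'$
$$a_l-a_{l'}\equiv\sum_{j=0}^{f-1}d_jp^j\pmod{q-1}\quad\text{with}\quad N\le d_j\le p-1-N.$$
A simple $\HH$-module is generic if the characters of $H$ in it are generic.
\end{defi}

A generic $\chi$ differs from every $\chi^{s_i}$. Hence a generic simple supersingular module contains an $H$-eigenvector which is killed by all the $T_i$.

\section{Local cohomology of Lubin--Tate groups}\label{LT}

In this section $p$ is odd, $q=p$ and $e\geq2$.

\subsection{Definitions}
Let $\XX$ be the Lubin--Tate formal $\oo$-module with logarithm $\ell(x)=\sum_{i\geq0}\varpi^{-i}x^{p^i}$, see \cite[\S8.3]{Ha}. We only use its reduction modulo $\varpi$. There $\varpi$ acts by $x\mapsto x^p$ and $[a]$ acts by $x\mapsto ax$. As $e\geq2$ we have $\ell'\equiv1\pmod\varpi$, so both partial derivatives of the group law equal $1$. Since the group law commutes with $\Fp^\times$, all its terms have degree congruent to $1$ modulo $p-1$. Therefore
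\begin{equation}\label{law}
x+_\XX y=x+y+\Phi(x^p,y^p),
\end{equation}
where $\Phi\in xy\,\Fp[[x,y]]$ has no term of degree less than $p$.

Let $R=\bigcup_m k[[x_1^{1/p^m},\dots,x_n^{1/p^m}]]$. An integral matrix $g\in G$ acts on the $k$-algebra $R$ by
$$gx_j=[g_{1j}]_\XX(x_1)+_\XX\dots+_\XX[g_{nj}]_\XX(x_n).$$
The scalar $\varpi$ acts by the automorphism $\varphi:x_j\mapsto x_j^p$, so the action extends to $G$. By (\ref{law}), for $g\in K$ we have
\begin{equation}\label{linear}
gx_j\equiv\sum_l\bar g_{lj}x_l\pmod{(x_1^p,\dots,x_n^p)},
\end{equation}
and for $g\in I_1$ we have
\begin{equation}\label{second}
gx_1=x_1+\sum_j\gamma_j(g)x_j^p+\delta_g(x_1^p,\dots,x_n^p).
\end{equation}
Here $\gamma_j(g)\in\Fp$ is the class of $(g-1)_{j1}/\varpi$, and $\delta_g$ has no term of degree less than $p$. If $g$ is diagonal or elementary, then $\delta_g$ involves at most one variable besides $x_1$.

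\begin{defi}
Let $S=H^n_{(x_1,\dots,x_n)}(R)$ be the top local cohomology of $R$.
\end{defi}

The \v Cech complex gives $S$ the basis of \emph{monomials}
$$\mon{a_1,\dots,a_n}=x_1^{-a_1}\cdots x_n^{-a_n},\qquad a_j\in\ZZ[1/p],\quad a_j>0.$$
The symbol is read as $0$ if some $a_j\leq0$. By functoriality $G$ acts on $S$, compatibly with the $R$-module structure. Diagonal and elementary matrices act by substitution followed by binomial expansion. Permutation matrices permute the variables and multiply by the sign. In particular
$$\Pi\mon{a_1,\dots,a_n}=(-1)^{n-1}\mon{a_2,\dots,a_n,pa_1}.$$
The $m$-th congruence subgroup changes $x_j$ only modulo $(x_1^{p^m},\dots,x_n^{p^m})$, so $S$ is smooth. Each monomial is an $H$-eigenvector. Its character is determined by its \emph{type}, the class of $(a_1,\dots,a_n)$ in $(\ZZ/(p-1))^n$.

The letters $P$ and $Q$ will denote integral powers of $p$, possibly less than $1$. Let $S[Q]$ be the span of the monomials with all $a_j\leq Q$. It is the annihilator of $(x_1^Q,\dots,x_n^Q)$.

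\begin{lem}\label{box}
The map $x^c\mapsto x^{Pc}\mon{pP,\dots,pP}$ is a $K$-equivariant embedding
$$k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)\otimes{\det}^{-1}\hookrightarrow S,$$
where $K$ acts on the left hand side linearly, through $\GL_n(\Fp)$.
\end{lem}
\begin{proof}
By (\ref{linear}) and the transformation law for a change of parameters, $K$ acts on $\mon{pP,\dots,pP}$ by $\det^{-1}$. This vector is killed by the $x_j^{pP}$, and we apply (\ref{linear}) again.
\end{proof}

\begin{defi}
A monomial is standard if it has the form
$$\mon{P,\dots,P,bP,pP,\dots,pP},\qquad1\leq b\leq p,$$
with $bP$ in any position. Let $W$ be the span of the standard monomials.
\end{defi}

The exponents of a standard monomial are non-decreasing, and its type has at most one entry different from $1$. Put $v_\beta=\mon{1,\dots,1,\beta}$. Then $W=\bigoplus_{\beta=2}^pW_\beta$, where $W_\beta$ has the basis $\Pi^mv_\beta$, $m\in\ZZ$.

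\begin{lem}\label{module}
The space $W_\beta$ is an $\HH$-submodule of $S^{I_1}$. For $\lambda\in k^\times$ the module $W_\beta/(\varphi-\lambda)W_\beta$ is simple, supersingular and of dimension $n$.
\end{lem}
\begin{proof}
Under Lemma \ref{box} the standard monomials in $W_\beta$ correspond to the $x_1^{p-1}\cdots x_{l-1}^{p-1}x_l^{p-\beta}$, which are fixed by $I_1$. For $1\leq i<n$ the operator $T_i$ sends $x_i^ax_{i+1}^b$ to $\pm\sum_{c\in\Fp}x_i^b(x_{i+1}+cx_i)^a$. This is zero unless $(a,b)=(p-1,0)$, in which case $T_i$ acts by $-1$. The action of $T_0$ is obtained by conjugating by $\Pi$.

So if $\beta<p$, all the $T_i$ kill $v_\beta$, and $H$ acts on it by $\det^{-1}\varepsilon_n^{1-\beta}$. If $\beta=p$, then $T_{n-1}$ acts on $v_\beta$ by $-1$ and the other $T_i$ kill it. In both cases the vectors $\Pi^mv_\beta$, $0\leq m<n$, carry distinct supersingular characters of $\HH_{\rm aff}$. In the quotient $\Pi$ permutes these lines cyclically.
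\end{proof}

\subsection{Computation of the invariants}
Let $\gamma=\diag(1+\varpi,1,\dots,1)$. It fixes $x_2,\dots,x_n$, and by (\ref{second})
\begin{equation}\label{torus}
(\gamma-1)x_1^{-bP}=-b\,x_1^{-bP+(p-1)P}+\text{poles of smaller order}\qquad(b\in\ZZ_{>0}).
\end{equation}

\begin{thm}\label{invariants}
We have $S^{I_1}=W$.
\end{thm}
\begin{proof}
Suppose not, and let $\nu\geq1$ be the least number of non-standard monomials in a vector of $S^{I_1}\setminus W$. Thus
\begin{equation}\label{minimal}
\text{an invariant vector with fewer than $\nu$ non-standard monomials lies in $W$.}
\end{equation}
There is an invariant $H$-eigenvector $w$ with exactly $\nu$ monomials, none of them standard. Applying a power of $\varphi$ we may assume that its exponents are integers. Among such vectors we choose one for which the sum of all the exponents is minimal.

Let $Q\geq1$ satisfy $w\in S[pQ]$ and $w\notin S[Q]$, and let $i$ be minimal with $x_i^Qw\neq0$. By (\ref{linear}) the vector $x_i^Qw$ is invariant. It lies in $W$, since otherwise it would contradict the choice of $w$. We replace $w$ by $\Pi^{i-1}w$, which is still in $S[pQ]$ and has integral exponents. Putting $u_j=x_j^Qw$, we then have $0\neq u_1\in W$.

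\textit{Step 1.} We claim that for some $a$ with $1\leq a\leq p-1$
\begin{equation}\label{uone}
u_1=\sum_{P\leq Q/p}c_P\mon{aP,pP,\dots,pP}.
\end{equation}
A standard monomial is either $\mon{aP,pP,\dots,pP}$ with $1\leq a\leq p-1$, or $\mon{P,bP,\dots}$ with $1\leq b\leq p-1$. The element $g=\iota_1(u(1))$ fixes $x_1$, so it fixes $x_1^{Q-1}w$. This vector is obtained from $u_1$ by raising every first exponent by $1$ and adding monomials with first exponent $1$. The latter are fixed by $g$, and so is $\mon{aP+1,pP,\dots,pP}$. On the other hand
$$(g-1)\mon{P+1,bP,\dots}=-b\mon{1,(b+1)P,\dots}.$$
These monomials are distinct, because $(b+1)P$ determines $b$ and $P$. So $u_1$ has no monomial of the second kind. The type of $w$ determines $a$. Finally $P\leq Q$ as $w\in S[pQ]$, and $P=Q$ would give a standard monomial of $w$.

\textit{Step 2.} We claim that $a\leq p-2$ and that $w$ has a monomial in $S[Q]$. Choose $P$ with $c_P\neq0$. The coefficient of $(x_2\cdots x_n)^{-pP}$ in $w$ is a $\gamma$-invariant polar part in $x_1$. By (\ref{uone}) its only term of order greater than $Q$ is $c_Px_1^{-(Q+aP)}$. By (\ref{torus}) it must contain a further term, of order greater than $Q+(a-p+1)P$. This order is at most $Q$, which gives both claims.

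\textit{Step 3.} We claim that for every $j$
\begin{equation}\label{uj}
u_j=\sum_Pc_P\,x_j^P\mon{(a+1)P,pP,\dots,pP}.
\end{equation}
Denote the right hand side by $u_j'$, so that $u_1'=u_1$. For $g\in I_1$, (\ref{linear}) gives $gu_j=u_j+\sum_{l<j}\bar g_{lj}u_l$. By Lemma \ref{box} the $u'_j$ satisfy the same equations. By induction on $j\geq2$ we may therefore assume that $u_j-u_j'$ is invariant.

The monomials of $u_j$ correspond to those of $w$ with $j$-th exponent greater than $Q$. The monomials of $u'_j$ correspond to those of $w$ with first exponent greater than $Q$. These two sets are disjoint by (\ref{uone}), and by Step 2 they do not exhaust $w$. So $u_j-u_j'\in W$ by (\ref{minimal}). Its type has first entry $a+1$ and $j$-th entry $0$, and neither is $1$ modulo $p-1$. Hence $u_j=u_j'$.

\textit{Step 4.} Applying a power of $\varphi$, we now normalise $Q=p$. The $u_j$ lie in $S[p]$, so $w$ is killed by $(x_1^p,\dots,x_n^p)^2$. By (\ref{second})
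\begin{equation}\label{multiply}
(g-1)(x_1^mw)=m\,x_1^{m-1}\sum_j\gamma_j(g)u_j\qquad(g\in I_1,\ m\geq1).
\end{equation}

Suppose that $c_1=0$. Then $x_1$ kills every $u_j$, so $x_1^2w$ is invariant. Multiplication by $x_1^2$ kills the monomials of $w$ with second exponent greater than $p$, and there is at least one by (\ref{uj}). So $x_1^2w\in W$ by (\ref{minimal}). But it contains $\mon{p-2+aP,pP,\dots,pP}$ for some $P\leq1/p$, whose first exponent exceeds the second. This is a contradiction.

\textit{Step 5.} Hence $c=c_1\neq0$. Put $z=\mon{1,p,\dots,p}$. By (\ref{uj}) and (\ref{multiply}),
$$(g-1)(x_1^{a+1}w)=(a+1)c\sum_j\gamma_j(g)x_jz.$$
If $g\in I_1$ is diagonal or elementary, then $\delta_g(x_1,\dots,x_n)$ kills $z$, and so $(g-1)(x_1^{1/p}z)=\sum_j\gamma_j(g)x_jz$. Such elements generate $I_1$. Therefore
$$w'=x_1^{a+1}w-(a+1)c\,x_1^{1/p}z$$
is invariant. Multiplication by $x_1^{a+1}$ kills $\mon{a+1,2p-1,p,\dots,p}$ and sends $\mon{p+a,p,\dots,p}$ to a standard monomial. Both occur in $w$. So $w'$ has at most $\nu-1$ non-standard monomials, and $w'\in W$. The only standard monomial of the type of $w'$ whose last $n-1$ exponents equal $p$ is $\mon{p-1,p,\dots,p}$. It follows that the coefficient of $(x_2\cdots x_n)^{-p}$ in $w$ is
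$$c\,x_1^{-(p+a)}+(a+1)c\,x_1^{-(a+2-1/p)}+\text{poles of order at most }a+1.$$
We apply $\gamma-1$. By (\ref{torus}) the coefficient of $x_1^{-(a+1)}$ in the result is $-ac+(a+1)c=c\neq0$. This contradicts the invariance of $w$.
\end{proof}

\subsection{Specialisation}
The space $S$ is free over $A=k[\varphi^{\pm1}]$, on a set of representatives of the $\varphi$-orbits of monomials. For $\lambda\in k^\times$ put $S_\lambda=S/(\varphi-\lambda)S$.

Let $S'=\bigoplus_{a>0}kx^{-a}$ be the analogue of $S$ in one variable, so that $S=S'^{\otimes n}$. Put $D=1+\varpi\oo$ and $V=S'^D$. The \emph{numerator} of a positive $a\in\ZZ[1/p]$ is the integer prime to $p$ in $p^\ZZ a$.

\begin{lem}\label{bounded}
There is an integer $C$ such that every exponent occurring in an element of $V$ has numerator at most $C$.
\end{lem}
\begin{proof}
It is enough to show that the free $A$-module $V$ has finite rank. As $S'/V$ is torsion free, $V/(\varphi-1)V$ embeds in $(S'/(\varphi-1)S')^D$. Put $E=\Fp((x))$ and $\wp(y)=y^p-y$. Then
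$$S'/(\varphi-1)S'=k\otimes_{\Fp}E/(\Fp[[x]]+\wp E),$$
and $E/(\Fp[[x]]+\wp E)$ is the quotient of $E/\wp E=H^1(E,\Fp)$ by $\Fp$. Since $H^1(D,\Fp)$ is finite, it suffices to prove that $H^1(E,\Fp)^D$ is finite.

Let $F_\infty$ be the Lubin--Tate extension of $F$, with Galois group $\oo^\times$. Its field of norms is $E$, with $\oo^\times$ acting through $\XX$. Hence $H^1(E,\Fp)\cong H^1(F_\infty,\Fp)$ equivariantly, see \cite{Wi} and \cite[\S1.4]{Sn}. The field $F_1=F_\infty^D$ is a finite extension of $\Qp$, so both ends of the exact sequence
$$H^1(F_1,\Fp)\rightarrow H^1(F_\infty,\Fp)^D\rightarrow H^2(D,\Fp)$$
are finite.
\end{proof}

\begin{prop}\label{special}
For all but finitely many $\lambda\in k^\times$ we have $S_\lambda^{I_1}=W/(\varphi-\lambda)W$.
\end{prop}
\begin{proof}
If $Z$ is a free $A$-module, the functor $Y\mapsto(Y\otimes_kZ)/(\varphi\otimes\varphi-\lambda)$ is exact on $A$-modules. So it commutes with taking invariants under the finitely generated pro-$p$ group $D$. Applying this to one variable at a time, we see that the invariants in $S_\lambda$ of the diagonal group $D^n$ are the image of $V^{\otimes n}$. Thus any $w\in S_\lambda^{I_1}$ is a combination of classes of monomials whose exponents have numerators at most $C$.

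Lift $w$ to $\tilde w\in S$ using the monomials whose second exponent is an integer prime to $p$. Let $\mon{a,b,\dots}$ be a monomial of $\tilde w$ with $a$ maximal. We claim that $a\leq(C+1)^2$. Suppose not; then $p$ divides the integer $a$. Let $g=\iota_1(u(1))$. All the monomials of $(g-1)\tilde w$ have first exponent at most $a-1$ and integral second exponent. By (\ref{law}), $\mon{a-1,b+1,\dots}$ is one of them.

As $(g-1)\tilde w\in(\varphi-\lambda)S$, it also contains $\varphi^{m}\mon{a-1,b+1,\dots}$ for some $m\neq0$. Necessarily $m<0$, and $p^{-m}\leq b+1\leq C+1$. So its first exponent $p^m(a-1)$ is not an integer and is greater than $C$. But $g$ changes first exponents only by subtracting integers, and the non-integral exponents of $\tilde w$ are less than $C$. This proves the claim.

Hence $a_1/a_2\leq(C+1)^2$ for every monomial of $w$. Applying this to $\Pi w,\dots,\Pi^{n-1}w$ gives the same bound for $a_2/a_3,\dots,a_n/(pa_1)$. Only finitely many $\varphi$-orbits of monomials satisfy these bounds and have numerators at most $C$. Together with $W$ they span a direct summand $S_0$ of $S$ of finite rank, which is independent of $\lambda$.

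Let $g_1,\dots,g_d$ be topological generators of $I_1$. The $A$-linear map $(g_i-1)_i:S_0\rightarrow S^d$ has kernel $W$, by Theorem \ref{invariants}. Its image lies in a direct summand of finite rank. So the formation of its kernel commutes with reduction modulo $\varphi-\lambda$ for all but finitely many $\lambda$.
\end{proof}

The next relation will separate the representations for different values of the parameter. Let $G^0=\{g\in G:\det g\in\oo^\times\}$.

\begin{lem}\label{relation}
If $3\leq\beta\leq p-2$, then $\Pi v_\beta\in k[G^0]\,v_\beta$.
\end{lem}
\begin{proof}
We only act on the last two variables, which we call $x,y$. We have to obtain $\mon{\beta,p}$ from $\mon{1,\beta}$. By Lemma \ref{box}, $\mon{2,\beta-1}$ lies in the $\GL_2(\oo)$-span of $\mon{1,\beta}$.

In the expansions below $\Phi$ does not contribute. For the expansion of $\mon{2,\beta-1}$ and of $\mon{\beta+p-1,1}$ this is because the terms of $\Phi$ which are not killed by the power of $x$ are divisible by $y^{p(p-1)}$. For $\mon{\beta,2-1/p}=y^{1/p}\mon{\beta,2}$ it is because $\beta+2\leq p$. Thus, for $c\in\Fp$,
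$$u([c]/\varpi)\mon{2,\beta-1}=\sum_{0\leq l<2p}\binom{1-\beta}{l}c^l\mon{2-l/p,\beta-1+l}.$$
For $l=1,\,p,\,2p-1$ the binomial coefficient equals $1-\beta,\,-1,\,0$. Multiplying by $c^{-1}$, summing over $c\neq0$ and applying $s$, we obtain
$$-(\beta-1)\mon{\beta,2-1/p}-\mon{\beta+p-1,1}.$$
Now apply $\sum_{c\in\Fp}u([c])$. The first term gives $0$, since $u([c])\mon{\beta,2-1/p}$ is a polynomial in $c$ of degree at most $\beta<p-1$. The second gives $\mon{\beta,p}$.
\end{proof}

\section{Lowering operators}\label{KM}

In this section $f\geq2$ and $\chi=\prod_l\varepsilon_l^{a_l}$ is a generic character. In particular $p>2N>n$. For $i\in\ZZ/n$ and $j\in\ZZ/f$ put $\alpha_{i,j}=(\varepsilon_i/\varepsilon_{i+1})^{p^j}$, let $r_{i,j}$ be the digits of $a_i-a_{i+1}$, and let
$$X_{i,j}=-\sum_{a\in\Fq^\times}a^{-p^j}\iota_i(u([a])),\qquad Y_{i,j}=-\sum_{a\in\Fq^\times}a^{-p^j}\iota_i(u^-([a])).$$
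These elements of $k[G]$ multiply the character of an $H$-eigenvector by $\alpha_{i,j}$ and by $\alpha_{i,j}^{-1}$ respectively. If $l\neq i$ the corresponding root subgroups commute, so
\begin{equation}\label{commute}
[X_{l,j},Y_{i,j'}]=0\qquad(l\neq i).
\end{equation}

\subsection{Weights of a minimal parahoric}
Until the end of Subsection \ref{good} we fix $i$, and write $\alpha_j$, $r_j$, $X_j$, $Y_j$, $\psi^s$ for $\alpha_{i,j}$, $r_{i,j}$, $X_{i,j}$, $Y_{i,j}$, $\psi^{s_i}$. Let $\PP$ be the group generated by $I$ and $\iota_i(\GL_2(\oo))$, and let $\PP_1$ be its pro-$p$ radical. Then
$$\Gamma=\PP/\PP_1\cong\GL_2(\Fq)\times(\Fq^\times)^{n-2}.$$
Let $B=HU$ be the image of $I$ in $\Gamma$. Let $\oo_0\subseteq\oo$ be the ring of Witt vectors of $\Fq$, and put
$$L=H\cdot\iota_i(\SL_2(\oo_0)),\qquad L_1=L\cap\PP_1.$$
Then $L_1$ is the first congruence subgroup of $\iota_i(\SL_2(\oo_0))$, and $L/L_1=\Gamma$.

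For $\psi\neq\psi^s$ let $\sigma(\psi)$ be the irreducible representation of $\Gamma$ with $\sigma(\psi)^U\cong\psi$. Its restriction to $\SL_2(\Fq)$ is $\bigotimes_j(\Sym^{r_j(\psi)}k^2)^{\mathrm{Fr}^j}$, which defines the digits $r_j(\psi)$. The elements $X_j$ and $Y_j$ act as the usual raising and lowering operators of $\mathfrak{sl}_2$ on the $j$-th factor.

For an array of integers $m=(m_{l,j})$ put $\chi_m=\chi\prod_{l,j}\varepsilon_l^{m_{l,j}p^j}$ and $|m|=\max|m_{l,j}|$. We call $\chi_m$ \emph{near} if $|m|\leq e+1$. In that case
$$r_j(\chi_m)=r_j+m_{i,j}-m_{i+1,j}\in[2,p-3].$$
For $\psi$ near and $J\subseteq\ZZ/f$ put
$$\theta_J(\psi)=\psi\prod_{j\in J}\alpha_j^{-r_j(\psi)-\epsilon_j},$$
where $\epsilon_j=0$ if $j-1\in J$ and $\epsilon_j=1$ otherwise. So $\theta_\emptyset(\psi)=\psi$ and $\theta_{\ZZ/f}(\psi)=\psi^s$. We call $\sigma(\theta_J(\psi))$ \emph{bad} if $J\neq\emptyset$.

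\begin{lem}\label{digits}
Let $\chi_m$ be near.
\begin{itemize}
\item[(i)] The character $\theta_J(\chi_m)$ determines $J$ and $m$.
\item[(ii)] If $\theta_J(\chi_m)$ is conjugate to $\chi$, then $m=0$ and $J$ is $\emptyset$ or $\ZZ/f$.
\end{itemize}
\end{lem}
\begin{proof}
We use the following remark:
\begin{equation}\label{unique}
\text{if }\sum_jb_jp^j\equiv0\pmod{q-1}\text{ and all }|b_j|<p-1,\text{ then all }b_j=0.
\end{equation}
We have $\theta_J(\chi_m)=\chi_{m'}$, where $m'$ agrees with $m$ except that for $j\in J$
$$m'_{i,j}=m_{i+1,j}-r_j-\epsilon_j,\qquad m'_{i+1,j}=m_{i,j}+r_j+\epsilon_j.$$
Since $N\geq2e+4$, each entry of $m'$ ranges over an interval of length less than $p-1$. By (\ref{unique}) the character determines $m'$. Moreover $j\in J$ if and only if $m'_{i,j}<-e-1$. This gives (i).

In (ii) we have $a_i+\sum_jm'_{i,j}p^j\equiv a_l$ for some $l$. If $l=i$, then all $m'_{i,j}$ vanish and $J=\emptyset$. If $l\neq i$, then by (\ref{unique}) the $-m'_{i,j}$ are the digits of $a_i-a_l$. These are at least $N$, so $J=\ZZ/f$. In both cases $\chi_m$ is conjugate to $\chi$, and the same comparison in each entry gives $m=0$.
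\end{proof}

\begin{lem}\label{finite}
Let $\psi$ be near.
\begin{itemize}
\item[(i)] The representation $\Ind_B^\Gamma\psi$ is multiplicity free, with constituents $\sigma(\theta_J(\psi))$, cosocle $\sigma(\psi)$ and socle $\sigma(\psi^s)$. If $w$ is its canonical generator, then $wT_i$ generates the socle. As a representation of $B$ it is the direct sum of $kw$ and a free $k[U]$-module.
\item[(ii)] The characters of $H$ in $H^1(U,\sigma(\psi))$ are the $\theta_{\{j\}}(\psi)$. Those in $H_1(U,\sigma(\psi))$ are the $\theta_{\{j\}}(\psi)^s$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) is due to Bardoe and Sin, see \cite[Lemma 2.2, Theorem 2.4]{BP}; the last assertion is the Bruhat decomposition. For (ii), $k[U]=\bigotimes_jk[X_j]/(X_j^p)$, and $\sigma(\psi)$ is the module $\bigotimes_jk[X_j]/(X_j^{r_j(\psi)+1})$. Now use the K\"unneth formula.
\end{proof}

The following is a form of \cite[Proposition 2.21]{Hu}. We include the short proof.

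\begin{lem}\label{witt}
A finite dimensional representation of $L$ whose constituents have the form $\sigma(\psi)$, with $\psi$ near, is semi-simple. In particular $L_1$ acts trivially on it.
\end{lem}
\begin{proof}
Let $0\rightarrow\sigma\rightarrow V\rightarrow\tau\rightarrow0$ be an extension of two such constituents. The action of $L_1$ is given by a homomorphism $L_1\rightarrow\Hom(\tau,\sigma)$, which factors through $\mathfrak{sl}_2(\Fq)$. This amounts to $\SL_2(\Fq)$-equivariant maps
$$\beta_j:\mathfrak{sl}_2(k)^{\mathrm{Fr}^j}\otimes\tau\rightarrow\sigma.$$
Suppose that $\beta_j\neq0$. By the Clebsch--Gordan rule $\beta_j$ only affects the $j$-th tensor factor of $\tau$. The upper nilpotent matrix $\mathsf x$ generates $\mathfrak{sl}_2$ under conjugation. So the image of $\beta_j(\mathsf x\otimes\cdot)$ is the tensor product of a non-zero subspace of the $j$-th factor of $\sigma$ with all the other factors. As $j-1\neq j$, this image is not contained in $X_{j-1}\sigma$. On the other hand
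$$X_{j-1}^p=-\sum_aa^{-p^j}\iota_i(u(p[a]))$$
acts on $V$ as $\beta_j(\mathsf x\otimes\cdot)$. Since $X_{j-1}^{p-1}$ kills $\tau$, we have $X_{j-1}^pV\subseteq X_{j-1}\sigma$. This is a contradiction, so $V$ is a representation of $\Gamma$.

By Lemmas \ref{digits}(i) and \ref{finite}(ii), the line $\tau^U$ lifts to an $H$-stable line in $V^U$. This line generates a quotient of a principal series, whose radical has only bad constituents. As $\sigma$ is not bad, the extension splits.
\end{proof}

\subsection{Good subrepresentations}\label{good}
From now on $\pi$ is a representation of $G$ such that
\begin{equation}\label{hyp}
\text{every character of $H$ in $\pi^{I_1}$ is conjugate to $\chi$.}
\end{equation}

\begin{defi}
A finite dimensional $\PP$-subrepresentation of $\pi$ is good if its constituents have the form $\sigma(\chi_m)$ with $|m|\leq e$. A vector is good if it lies in a good subrepresentation.
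\end{defi}

Sums of good subrepresentations are good.

\begin{lem}\label{sltwo}
Let $w$ be a good $H$-eigenvector with character $\chi_m$, where $|m|\leq e$. Then $[X_j,Y_{j'}]w=\delta_{jj'}\,r_j(\chi_m)w$.
\end{lem}
\begin{proof}
By Lemma \ref{witt} we may compute in an irreducible $\sigma(\chi_{m'})$ with $|m'|\leq e$. It has a basis of weight vectors with characters $\chi_{m'}\prod_j\alpha_j^{-k_j}$, where $0\leq k_j\leq r_j(\chi_{m'})$. On such a vector $[X_j,Y_j]$ acts by $r_j(\chi_{m'})-2k_j$. If the character is $\chi_m$, then (\ref{unique}) gives $k_j=m'_{i,j}-m_{i,j}=m_{i+1,j}-m'_{i+1,j}$. So this scalar is $r_j(\chi_m)$.
\end{proof}

\begin{lem}\label{bad}
Let $\GG$ be good. Let $Z\subseteq(\pi/\GG)^{\PP_1}$ be a finite dimensional subrepresentation with only bad constituents, and let $\tilde Z$ be its preimage in $\pi$. Then $\tilde Z=\GG+\tilde Z^{\PP_1}$. Moreover, if $\psi$ is near and $\theta_J(\psi)$ occurs in $Z^U$, then $\psi=\chi$.
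\end{lem}
\begin{proof}
The graded pieces of the congruence filtration of $\PP_1$ are algebraic representations of $\Gamma$ over $\Fq$. Their weights have the form $\varepsilon_l/\varepsilon_{l'}$, and their constituents have dimension at most $3$. So the constituents of $H^1(\PP_1,k)$ are Frobenius twists of such representations. By d\'evissage and the Clebsch--Gordan rule, the constituents of $H^1(\PP_1,\GG)$ have the form $\sigma(\psi)$ with $\psi$ near. None of these is bad, so the connecting map $Z\rightarrow H^1(\PP_1,\GG)$ vanishes. This gives the first claim, and an exact sequence
$$\tilde Z^{I_1}\rightarrow Z^U\rightarrow H^1(U,\GG^{\PP_1}).$$
By Lemma \ref{witt}, Lemma \ref{digits}(ii) and (\ref{hyp}), $\GG^{\PP_1}$ is a direct sum of copies of $\sigma(\chi)$. So a character of $Z^U$ is conjugate to $\chi$ or equal to some $\theta_{\{j\}}(\chi)$. We conclude by Lemma \ref{digits}.
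\end{proof}

Let $v_0$ span $\sigma(\chi)^U$, and let $E$ be the $B$-subrepresentation $kv_0\oplus kY_1v_0$ of $\sigma(\chi)$. Recall that the index $1$ here refers to $j\in\ZZ/f$.

\begin{prop}\label{step}
Let $\GG$ be good, and let $w\in\pi$ be an $H$-eigenvector with character $\chi_m$, where $|m|\leq e$. Suppose that its image $\bar w$ in $\pi/\GG$ is fixed by $I_1$. Then $w$ is good in each of the following cases:
\begin{itemize}
\item[(i)] $m\neq0$;
\item[(ii)] $m=0$, $w$ is fixed by $L_1$, and there is an $I$-equivariant map $E\rightarrow\pi/\GG$ which sends $v_0$ to $\bar w$.
\end{itemize}
\end{prop}
\begin{proof}
We may assume that $\bar w\neq0$. The $\PP$-span $V$ of $\bar w$ is a quotient of $\Ind_B^\Gamma\chi_m$. Its radical $Z$ has only bad constituents, and we have to show that $Z=0$. If $Z\neq0$, then $Z^U$ contains some $\theta_J(\chi_m)$, so $m=0$ by Lemma \ref{bad}. This proves (i). Suppose that we are in case (ii) and that $Z\neq0$.

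\textit{Step 1.} We claim that $V=\Ind_B^\Gamma\chi$. The space $\GG+kw$ is a representation of $(L\cap I)/L_1=B$. The character $\chi$ does not occur in $H^1(U,\GG)$, by Lemmas \ref{digits}--\ref{witt}. So after changing $w$ by an element of $\GG$, its $L$-span $V_0$ is a quotient of $\Ind_B^\Gamma\chi$. The radical $Z_0$ of $V_0$ maps onto $Z$, so it is non-zero and lies in $\tilde Z$.

By Lemma \ref{bad}, $\tilde Z/\tilde Z^{\PP_1}$ is a quotient of $\GG$ and has no bad constituent. Hence $Z_0\subseteq\pi^{\PP_1}$. By (\ref{hyp}) and Lemma \ref{digits}(ii), the socle of $Z_0$ is $\sigma(\chi^s)$. By Lemma \ref{finite}(i), $V_0=\Ind_B^\Gamma\chi$ and $V_0\cap\GG=0$. The claim follows.

\textit{Step 2.} Put $\psi=\chi\alpha_1^{-1}$, and let $V'\supseteq V$ be the $\PP$-span of the image of $E$. Then $V'$ is a quotient of $\Ind_B^\Gamma E$, and $V'/V$ is a quotient of $\Ind_B^\Gamma\psi$. We claim that $V'/V$ is $0$ or $\sigma(\psi)$.

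The maps $E\subset\sigma(\chi)$ and $E\rightarrow\psi$ induce a surjection $\Ind_B^\Gamma E\rightarrow\sigma(\chi)\oplus\sigma(\psi)$, whose kernel has only bad constituents. Let $Z'$ be the image of this kernel in $V'$. Then $Z'\cap V=Z$, and we must show that $Z'=Z$. If not, $(Z'/Z)^U$ contains some $\theta_J(\psi)$ with $J\neq\emptyset$.

Since $V^U\rightarrow(V/Z)^U$ is surjective, $H^1(U,Z)$ embeds in $H^1(U,V)=H^1(U,k\bar w)$. The characters of the latter are the $\chi\alpha_j^{-1}$, which differ from $\theta_J(\psi)$ by Lemma \ref{digits}(i). So $\theta_J(\psi)$ occurs in $Z'^U$. This contradicts Lemma \ref{bad}.

\textit{Step 3.} As $f\geq2$, Lemma \ref{digits}(i) shows that $\chi^s\neq\theta_{\{j\}}(\psi)$ for all $j$. By Lemma \ref{finite}(ii), $\Ext^1_B(\sigma(\psi),\chi)=0$. So the $B$-equivariant projection $V\rightarrow k\bar w$ extends to $V'$. The extension vanishes on $X_1V'$. But $X_1Y_1v_0=r_1v_0$, so $\bar w\in X_1V'$. This is a contradiction.
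\end{proof}

\subsection{The affine Lie algebra}
We now let $i$ vary, and write $L_1^{(i)}$ and ``$i$-good''. Let $\mathfrak g=\mathfrak{sl}_n(k[t^{\pm1}])\oplus k\mathsf c$ be the affine Lie algebra, with Chevalley generators $\mathsf x_i,\mathsf y_i,\mathsf h_i$, $i\in\ZZ/n$. We have $\mathsf c=\sum_i\mathsf h_i$ and
\begin{equation}\label{bracket}
[\mathsf y_1t^e,\mathsf x_1t^{-e}]=-\mathsf h_1+e\,\mathsf c.
\end{equation}
As $p$ is odd, the $\mathsf x_i$ generate the positive part $\mathfrak n$ of $\mathfrak g$, and the $\mathsf y_i$ generate the negative part. So there are Lie polynomials $\mathcal E$ and $\mathcal F$ with
$$\mathcal E(\mathsf x_i)=\mathsf y_1t^e,\qquad\mathcal F(\mathsf y_i)=\mathsf x_1t^{-e},$$
which are homogeneous of degree $e-1$ in the variable indexed by $1$ and of degree $e$ in each of the others.

Let $I'=I_1\cap\SL_n(F)$, and let $\mm$ be the augmentation ideal of $k[[I']]$.

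\begin{lem}\label{graded}
The $X_{i,j}$ span $\mm/\mm^2$. We have $g-1\in\mm^{ne-1}$ for all $g\in L_1^{(i)}$. Modulo $\mm^{ne}$, the element $\mathcal E(X_{i,0})$ is a linear combination of elements $g-1$ with $g\in L_1^{(1)}$.
\end{lem}
\begin{proof}
Filter $I'$ by the groups $I'_d=I'\cap(1+\mathfrak P^d)$, where $\mathfrak P$ is the radical of the Iwahori order. The graded Lie algebra is the $\Fq$-form $\mathfrak n(\Fq)$ of $\mathfrak n$, graded by height, with $t$ corresponding to $\varpi$. It is generated in degree $1$, so $(I'_d)$ is the lower central series. Hence $g\mapsto g-1$ induces a homomorphism of graded Lie algebras
$$k\otimes_{\Fp}\mathfrak n(\Fq)=\bigoplus_{j\in\ZZ/f}\mathfrak n\longrightarrow\bigoplus_d\mm^d/\mm^{d+1},$$
which is onto in degree $1$. It sends $\mathsf x_i$ in the $j$-th summand to $X_{i,j}$. This gives the first claim. The second holds because $L_1^{(i)}\subseteq I'_{ne-1}$. For the third, the root space of $\mathsf y_1t^e$ in $\mathfrak n(\Fq)$ consists of the classes of the elements $\iota_1(u^-(p[a]))$, and these lie in $L_1^{(1)}$.
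\end{proof}

\begin{prop}\label{noinvariant}
If $\pi$ satisfies (\ref{hyp}), then no non-zero $v\in\pi^{I_1}$ with character $\chi$ is killed by all the $T_i$.
\end{prop}
\begin{proof}
Suppose that $v$ is such a vector. We may assume that $v$ generates $\pi$, so that the central part of $I_1$ acts trivially. As $p>n$, the action of $I_1$ is determined by that of $I'$, and so by that of the $X_{i,j}$.

\textit{Step 1.} The vector $v$ is $i$-good for every $i$. Indeed, its span under the $i$-th parahoric is a quotient of $\Ind_B^\Gamma\chi$ in which $\sigma(\chi^s)$ does not occur, as $vT_i=0$. By (\ref{hyp}) and Lemma \ref{digits}(ii) its socle is $\sigma(\chi)$, so it equals $\sigma(\chi)$. Put $v_l=Y_{l,1}v$ for $l\in\ZZ/n$. By (\ref{commute}) and Lemma \ref{sltwo},
$$X_{l,1}v_l=r_{l,1}v,$$
and all the other $X_{i,j}$ kill $v_l$.

\textit{Step 2.} By a \emph{word} we mean a product $y=Y_{i_1,0}\cdots Y_{i_d,0}$ of length $d\leq ne-1$, in which each index occurs at most $e$ times. The vectors $yv$ and $yv_l$ have characters $\chi_m$ with $|m|\leq e$. We claim that they are $i$-good for every $i$.

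We argue by induction on $d$. Let $U_d$ be the span of the $y'v$ and $y'v_l$, for the words $y'$ of length less than $d$. Move $X_{l',j}$ through $y$ in the vector $X_{l',j}yz$, where $z$ is $v$ or $v_l$. Each commutator is applied to a vector which is good by induction. So it is given by (\ref{commute}) and Lemma \ref{sltwo}, and we obtain
\begin{equation}\label{move}
X_{l',j}\,yz=yX_{l',j}z+\text{a combination of vectors }y'z,
\end{equation}
where $y'$ is obtained by deleting a letter of $y$. The second term vanishes if $j\neq0$. In particular $\mm^{d+1}yv=0$.

Fix $i$, and let $\GG$ be the span of $U_d$ under the $i$-th parahoric. It is good. By (\ref{move}), $yv$ is fixed by $I_1$ modulo $\GG$. If its character is not $\chi$, then it is good by Proposition \ref{step}(i).

If its character is $\chi$, then all indices occur equally often in $y$. So $d\leq n(e-1)\leq ne-2$, and $L_1^{(i)}$ fixes $yv$ by Lemma \ref{graded}. By (\ref{move}), the map $v\mapsto yv$, $v_i\mapsto yv_i$ from $kv\oplus kv_i\cong E$ to $\pi/\GG$ commutes with $H$ and with all the $X_{l',j}$. So it is $I$-equivariant, and $yv$ is good by Proposition \ref{step}(ii).

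Finally, $yv_l$ is fixed by $I_1$ modulo a good subrepresentation containing $\GG$ and $yv$. Its character $\chi_m$ has $m_{l,1}\neq0$, so it is good by Proposition \ref{step}(i). This proves the claim.

\textit{Step 3.} The vector $w=\mathcal F(Y_{i,0})v$ is a combination of vectors $yv$, with $y$ a word of length $ne-1$. So it is $1$-good and is killed by $\mm^{ne}$. By Lemma \ref{witt} it is fixed by $L_1^{(1)}$. Lemma \ref{graded} now gives
$$\mathcal E(X_{i,0})w=0.$$

On the other hand, by Lemma \ref{sltwo} the formula (\ref{move}) for $X_{l,0}\,yv$ is the formula for the action of $\mathsf x_l$ in the Verma module of $\mathfrak g$ with highest weight $\mathsf h_i\mapsto r_{i,0}$. Computing in that module with (\ref{bracket}), we find
$$\mathcal E(X_{i,0})w=\Bigl(-r_{1,0}+e\sum_ir_{i,0}\Bigr)v.$$
As $\sum_i(a_i-a_{i+1})=0$, we have $\sum_{i,j}r_{i,j}p^j=c(q-1)$ for an integer $c$ with $0<c<n$. So $\sum_ir_{i,0}\equiv-c\pmod p$, and the scalar above is $-(r_{1,0}+ec)$. By genericity $0<r_{1,0}+ec<p$. Hence $v=0$, a contradiction.
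\end{proof}

\section{Supersingular representations}

\subsection{Totally ramified fields}
Let $p$ be odd, $q=p$ and $e\geq2$. For $2\leq\beta\leq p$ and $\mu\in k^\times$, let $\pi(\beta,\mu)$ be the subrepresentation of $S_{\mu^n}$ generated by $v_\beta$, twisted by the character $g\mapsto\mu^{-\val(\det g)}$. Then $\varpi$ acts trivially on $\pi(\beta,\mu)$. Put $M_\beta=W_\beta/(\varphi-1)W_\beta$.

\begin{thm}\label{existence}
For every $n\geq2$ and all but finitely many $\mu\in k^\times$, the representation $\pi(\beta,\mu)$ of $\GL_n(F)$ is irreducible, admissible and supersingular, and
$$\pi(\beta,\mu)^{I_1}\cong M_\beta$$
is a simple $\HH$-module of dimension $n$. If $3\leq\beta\leq p-2$, these representations are pairwise non-isomorphic.
\end{thm}
\begin{proof}
Let $\lambda=\mu^n$ be as in Proposition \ref{special}. The central subgroup $\Fp^\times$ acts on the various $W_\beta$ by distinct characters. So the invariants of the subrepresentation generated by $v_\beta$ are exactly $W_\beta/(\varphi-\lambda)W_\beta$. After the twist this module becomes $M_\beta$, which is simple and supersingular by Lemma \ref{module}. A non-zero subrepresentation has non-zero invariants, so it contains $v_\beta$. Hence $\pi(\beta,\mu)$ is irreducible. It is admissible and supersingular by the facts recalled in Section \ref{hecke}.

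Let $3\leq\beta\leq p-2$. By Lemma \ref{relation} there is $\rho\in k[G^0]$, independent of $\mu$, such that $\rho v_\beta=\mu\,\Pi v_\beta$ in $\pi(\beta,\mu)$. The vector $v_\beta$ spans an $H$-eigenspace of the invariants, so the isomorphism class determines $\mu$.
\end{proof}

\begin{remar}
Let $n=2$ and $3\leq\beta\leq p-2$. The unramified quadratic twist of $\pi(\beta,\mu)$ is $\pi(\beta,-\mu)$. The representations constructed in \cite{P} for $q=p$ are isomorphic to their unramified quadratic twists \cite[Proposition 6.28]{P}. So the $\pi(\beta,\mu)$ are not among them.
\end{remar}

\subsection{Larger residue fields}

\begin{thm}\label{obstruction}
Suppose that $q\neq p$. Let $\pi$ be a smooth representation of $\GL_n(F)$ such that $\pi^{I_1}$ contains a generic simple supersingular module $M$. Then $\pi^{I_1}$ contains a character of $H$ which is not conjugate to those of $M$. In particular $\pi^{I_1}$ is decomposable.
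\end{thm}
\begin{proof}
The module $M$ contains an eigenvector with a generic character which is killed by all the $T_i$. By Proposition \ref{noinvariant}, (\ref{hyp}) cannot hold.
\end{proof}

\begin{cor}\label{principal}
Suppose that $q\neq p$. If $\pi$ is an irreducible admissible representation of $\GL_n(F)$ and $\pi^{I_1}$ is a generic simple module, then $\pi$ is induced from a character of a Borel subgroup.
\end{cor}
\begin{proof}
By \cite[Theorem 1.1]{Her}, $\pi$ is parabolically induced from a tensor product of representations $\tau_a$ of groups $\GL_{n_a}(F)$. Each $\tau_a$ is supersingular or a twist of a generalised Steinberg representation. By the Bruhat--Iwahori decomposition, the characters of $H$ in $\pi^{I_1}$ are the conjugates of those in the pro-$p$ Iwahori invariants of $\bigotimes_a\tau_a$. These are therefore generic and mutually conjugate.

Suppose that $n_a\geq2$. The invariants of a twisted generalised Steinberg representation contain a character which factors through the determinant. This is not generic, so $\tau_a$ is supersingular. By Theorem \ref{obstruction} its invariants contain two non-conjugate characters, and then so do those of $\pi$. Hence all $n_a=1$.
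\end{proof}

\subsection{The group $\GL_2(F)$}

\begin{thm}\label{summary}
Let $F$ be a finite extension of $\Qp$, and let $M$ be a simple supersingular module of the pro-$p$ Iwahori Hecke algebra of $\GL_2(F)$.
\begin{itemize}
\item[(i)] If $q=p$, there is an irreducible admissible representation $\pi$ with $\pi^{I_1}\cong M$. If moreover $F\neq\Qp$ and $M$ is generic, there are infinitely many non-isomorphic such $\pi$.
\item[(ii)] If $q\neq p$ and $M$ is generic, there is no smooth representation $\pi$ with $\pi^{I_1}\cong M$.
\end{itemize}
\end{thm}
\begin{proof}
Part (ii) is a special case of Theorem \ref{obstruction}.

For (i), recall that $M$ is determined by a conjugacy class $\{\chi,\chi^s\}$ and by the scalar by which $\varpi$ acts \cite[\S2.1]{P}. The case $F=\Qp$ is due to Breuil and Vign\'eras \cite{Br,V1}. If $q=2$, then $\chi=\chi^s$, and after an unramified twist the representation $\pi_\gamma$ of \cite{P} has the required invariants, by \cite[Proposition 6.23, Theorem 6.25]{P}.

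In the remaining case $p$ is odd and $e\geq2$. The module $M_\beta$ contains the character $\det^{-1}\varepsilon_2^{1-\beta}$, and $\beta-1$ runs through all classes modulo $p-1$. So $M$ is the twist of some $M_\beta$ by a tame character of the determinant. If $M$ is generic, then $3\leq\beta\leq p-2$. We conclude by twisting the representations of Theorem \ref{existence} by the same character.
\end{proof}

\end{document}
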